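\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\aP}{\mathbf P}
\newcommand{\aE}{\mathbf E}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Gam}{\Gamma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\sG}{\mathsf G}

\title[Annealed and quenched invariance principles]
{Annealed and quenched invariance principles for random walks
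in i.i.d.\ environments without traps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a random walk in a uniformly elliptic i.i.d.\ environment on $\Z^d$,
$d\ge3$, whose local times grow more slowly than any power of time. We prove that
the annealed central limit theorem implies the quenched invariance principle. In
fact it is enough that the annealed walk spread polynomially faster than $n^{1/d}$.
We assume no symmetry, reversibility, ballisticity, small disorder, or decay of the
Green function.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$ and let $\cU$ be the set of the $2d$ unit vectors of $\Z^d$. Under a
probability measure $\bP$, let $\om=(\om_x)_{x\in\Z^d}$ be i.i.d.\ probability
vectors on $\cU$. We always assume uniform ellipticity: $\om_x(e)\ge\kappa$ for some
constant $\kappa>0$. The \emph{quenched} law $P^x_\om$ is the law of the Markov chain
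$X=(X_n)_{n\ge0}$ which starts at $x$ and steps from $y$ to $y+e$ with probability
$\om_y(e)$. The \emph{annealed} law is $\aP^x=\bE P^x_\om$, which we regard as a joint
law of $(\om,X)$. We put $\aP=\aP^0$, and write $E^x_\om$ and $\aE$ for the
expectations. Let $W$ be a standard Brownian motion in $\R^d$.

\begin{definition}
(i) The \emph{annealed CLT} holds if, for some $b_n\in\R^d$, the $\aP$-law of
$(X_n-b_n)/\sqrt n$ converges to a non-degenerate Gaussian law.\\
(ii) The \emph{annealed functional CLT} (AFCLT) holds if there are $\mathbf v\in\R^d$
and an invertible matrix $\Sigma$ such that, under $\aP$,
\begin{equation}\label{e:fclt}
\big(n^{-1/2}(X_{\lfloor nt\rfloor}-nt\mathbf v)\big)_{t\ge0}\Longrightarrow\Sigma W
\end{equation}
in the Skorokhod topology.\\
(iii) The \emph{quenched functional CLT} (QFCLT) holds if, for some non-random
$\mathbf v$ and invertible $\Sigma$, \eqref{e:fclt} holds under $P^0_\om$ for
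$\bP$-a.e.\ $\om$.
\end{definition}

Each of these statements implies the ones before it. Barlow, Burdzy and Tim\'ar
\cite{BBT} studied the converse for random conductances. Using self-adjointness, they
passed from annealed convergence to quenched convergence in $\bP$-probability. They
also built an ergodic environment in which almost sure convergence nevertheless fails.
Here we ask the same question for the model above, where there is no reversibility but
the environment is independent.

For ballistic walks whose regeneration times have enough moments, the QFCLT is due to
Berger and Zeitouni \cite{BZ} and to Rassoul-Agha and Sepp\"al\"ainen \cite{RS},
following Bolthausen and Sznitman \cite{BS}. A walk which is not directionally
transient has no regeneration times, and invariance principles for such walks have
needed special structure. See \cite{L} for balanced environments, \cite{BK,SZ} for
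small isotropic perturbations of simple random walk and of Brownian motion, and
\cite{BSZ} for walks with many coordinates that do not feel the environment. The recent
work \cite{O1,O2} on the directional zero--one law and on ballisticity does not treat
fluctuations at zero speed.

We use two conditions, both of which refer only to the annealed law.

\begin{definition}
Let $L_n$ be the number of visits of $X$ to $0$ up to time $n$. We say that there are
\emph{no traps} if
\begin{equation}\tag{NT}
\aE[L_n^p]=n^{o(1)}\quad\text{as }n\to\infty,\text{ for every }p\ge1.
\end{equation}
We say that the walk \emph{spreads} if there are $\alpha>0$ and a projection $\pi$
onto some $d'\le d$ of the coordinates such that, for independent copies
$X^1,\dots,X^{d'}$ of the annealed walk and all large $n$,
\begin{equation}\tag{SP}
\aE\Big[\,\big|\det(\pi X^1_n,\dots,\pi X^{d'}_n)\big|^{1/d'}\Big]\ge n^{1/d'+\alpha}.
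\end{equation}
\end{definition}

Condition (SP) says that by time $n$ the walk has spread over a volume polynomially
larger than the number of sites it can have visited. It holds, for instance, if three
of the coordinates satisfy a non-degenerate annealed CLT. The following is our main
result.

\begin{theorem}\label{T:main}
Let $d\ge2$, and suppose that \textup{(NT)} and \textup{(SP)} hold.\\
\textup{(a)} There is $\gamma>0$ such that for every $A$ and every $z\ne0$,
$$\bP\big(P^0_\om(X\text{ visits }z)>|z|^{-\gamma}\big)\le C_A|z|^{-A}.$$
In particular the walk is transient.\\
\textup{(b)} The QFCLT holds.
\end{theorem}

\begin{corollary}\label{C:main}
Let $d\ge3$, and suppose that \textup{(NT)} holds.\\
\textup{(a)} The annealed CLT, the AFCLT, the QFCLT and \textup{(SP)} are equivalent.\\
\textup{(b)} Suppose that the $\aP$-law of $(X_n-b_n)/a_n$ converges to a law not
carried by an affine hyperplane, where $a_n\ge n^\nu$ for some $\nu>1/d$. Then the
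QFCLT holds. Hence the limit is Gaussian and $a_n\asymp\sqrt n$.
\end{corollary}

\begin{remark}
(1) One expects (NT) to hold in every uniformly elliptic i.i.d.\ environment with
$d\ge2$. We do not prove this, and so we do not obtain an unconditional CLT. What we
show is that the walk can fail to be diffusive only by being trapped, or by being so
slow that (SP) fails.\\
(2) Condition (NT) concerns a single site and does not presuppose transience. Planar
simple random walk satisfies it, so (SP) cannot be omitted from
Theorem~\ref{T:main}(a). For $d=2$ see Remark~\ref{R:plane}.\\
(3) Under Sznitman's condition (T) the regeneration times have all moments \cite{Sz},
so (NT) holds. In this case we recover the QFCLT of \cite{BZ,RS} from the annealed CLT.\\
(4) Both conditions are immediate if three coordinates of $X$ form the same lazy simple
random walk in every environment. This is the model of \cite{BSZ}, where the method of
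cut times needs at least five such coordinates.
\end{remark}

Most of the work in deducing quenched statements from annealed ones is in part (a).
Start a walk from every site and run each for a time of order $T$. In
Section~\ref{s:flux} we show that, without traps, the expected number of walks passing
through any one site is at most $T^{1+o(1)}$. The tool is the revealment inequality of
Schramm and Steif \cite{SS}, which comes from the theory of noise sensitivity. In
Section~\ref{s:decay} we deduce from (SP) and the Pl\"unnecke--Ruzsa inequality that
polynomially more walks than this meet any given trajectory. They cannot all follow it
to its end, and this gives (a).

By (a), quenched expectations are nearly determined by the environment close to the
starting point. Section~\ref{s:hit} shows that the walk soon finds any local pattern
which it sees with reasonable annealed probability. It follows in Section~\ref{s:mom}
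that quenched expectations are nearly constant, and Section~\ref{s:clt} completes the
proof.

Several of the ingredients are familiar. The dependence of the Green function on one
site was exploited by Kalikow \cite{K}. Resampling single sites to control quenched
means appears in \cite{BS,BZ,RS}. That two walks behave independently until they touch
is basic to the work on the zero--one law \cite{ZM,O1}.

\section{Preliminaries}

We write $|x|$ for the $\ell^\infty$ norm, $B(x,r)$ for its closed balls in $\Z^d$,
$B(r)=B(0,r)$, and $\theta_x$ for the shifts of the environment. Constants $c,C$ may
depend on $\bP$ and may change from line to line. Condition (NT) is assumed from now on.

Events depending on a large parameter $T$ hold \emph{with overwhelming probability}
(w.o.p.) if, for every $A$, their complements have probability at most $C_AT^{-A}$,
uniformly in any other parameters. As in \cite{EKY}, $Y\prec Z$ means that
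$|Y|\le T^\eps Z$ w.o.p.\ for each $\eps>0$. We will use three facts without comment.
\begin{itemize}
\item Polynomially many such events hold simultaneously w.o.p. So a statement about the
environment seen from $0$ extends to all sites of a box of polynomial size.
\item If an event holds w.o.p.\ under $\aP$, then for each $A$, w.o.p.\ its
$P^0_\om$-probability is at least $1-T^{-A}$.
\item If all moments of $Y$ grow at most polynomially, then $Y\prec T^a$ if and only if
$\|Y\|_p\le T^{a+o(1)}$ for every $p$.
\end{itemize}

The quenched probability of a finite path involves only the sites from which the path
makes a step. Therefore, given finitely many finite paths, the environment at the other
sites is still i.i.d.\ with its original law, and is independent of the rest of the
environment. We call these sites \emph{fresh}.

Let $T\ge2$ and $\beta=1-1/T$. Let $\tau=\tau_T$ be independent of everything else, with
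$P(\tau>k)=\beta^k$ for $k\ge0$, so that its mean is $T$. For $S\subset\Z^d$ let
$\sigma_S=\min\{k\ge0:X_k\in S\}$, and set
$$G_S(x,y)=E^x_\om\,\#\{k<\tau\wedge\sigma_S:X_k=y\},\qquad
h_S(x)=P^x_\om(\sigma_S<\tau),\qquad N(S)=\sum_xh_S(x).$$
We put $G=G_\emptyset$, and write $z$ for $\{z\}$. We call $N(S)$ the \emph{flux} into
$S$. It depends only on the environment outside $S$. By translation invariance,
\begin{equation}\label{e:meanN}
\bE N(S)=\aE\big|S-\{X_k:k<\tau\}\big|,\qquad\text{and in particular}\qquad\bE N(z)\le T.
\end{equation}
We always have $G(x,y)\le T\beta^{|x-y|}$. By (NT) and the Markov property,
\begin{equation}\label{e:loc}
G(z,z)\prec1,\qquad\text{and}\qquad\max_z\#\{k\le T:X_k=z\}\prec1\ \text{ under }\aP.
\end{equation}

For a function $Y$ of the environment, let $\Delta_zY$ be the supremum of
$|Y(\om')-Y(\om)|$ over environments $\om'$, with entries at least $\kappa$, that agree
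with $\om$ off $z$.

Let $a(x,e)$ and $\zeta(e)$ be non-random complex numbers, with $a$ bounded and
$|\zeta(e)|=1$. Writing $\xi_k=X_{k+1}-X_k$, define
\begin{equation}\label{e:F}
F=\sum_{k<\tau\wedge\sigma_S}a(X_k,\xi_k)\prod_{j<k}\zeta(\xi_j),\qquad u(x)=E^x_\om F.
\end{equation}
For $x\notin S$ we have $u(x)=\sum_e\om_x(e)w(x,e)$, where
$w(x,e)=a(x,e)+\beta\zeta(e)u(x+e)$. Put
$$\Gam(x)=\sum_e\om_x(e)|w(x,e)-u(x)|^2.$$

\begin{lemma}\label{L:pert}
We have
$$\Delta_zu(x)\le C\,G_S(x,z)\,\Gam(z)^{1/2},\qquad
\sum_zG_S(x,z)\Gam(z)\le E^x_\om|F|^2.$$
\end{lemma}

\begin{proof}
Let $z\notin S$, and let primes refer to $\om'$. Subtracting the equations for $u$ and
$u'$ and iterating gives
$$|u'(x)-u(x)|\le G'_S(x,z)\Big|\sum_e\om'_z(e)\big(w(z,e)-u(z)\big)\Big|
\le\kappa^{-1/2}G'_S(x,z)\Gam(z)^{1/2}.$$
The ratio $G_S(x,z)/G_S(z,z)$ is a hitting probability which does not involve $\om_z$.
Also $1/G_S(z,z)=\sum_e\om_z(e)b_e$, where the escape probabilities $b_e\ge0$ do not
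involve $\om_z$. Hence $G'_S(x,z)\le\kappa^{-1}G_S(x,z)$, which proves the first bound.

On $\{k<\tau\wedge\sigma_S\}$, revealing $\xi_k$ changes the conditional expectation of
$F$ by a unimodular multiple of $w(X_k,\xi_k)-u(X_k)$. These martingale increments are
orthogonal, which gives the second bound.
\end{proof}

Off $S$, the function $h_S$ has the form \eqref{e:F} with $\zeta=1$ and
$a(x,e)=\beta1_{\{x+e\in S\}}$. In this case $w(x,e)=\beta h_S(x+e)$ and
$E^x_\om|F|^2\le h_S(x)$.

We need two inequalities for product measures. The first is the $L^p$ form of the
Efron--Stein inequality \cite[Theorem 2]{BBLM}, applied conditionally: for
$I\subset\Z^d$, $p\ge2$ and $Y\in L^p(\bP)$,
\begin{equation}\label{e:ES}
\big\|Y-\bE[Y\mid\om_x,\,x\notin I]\big\|_p
\le C_p\Big\|\Big(\sum_{z\in I}(\Delta_zY)^2\Big)^{1/2}\Big\|_p.
\end{equation}
The second is a consequence of the inequality of Schramm and Steif \cite{SS}. Since
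they work with bits, we repeat their argument. Let $\Phi^z$ denote the function
$\Phi(\om)$ with $\om_z$ resampled.

\begin{lemma}\label{L:SS}
On an extension of the probability space, let $\cA$ be a $\sigma$-field. Suppose that a
finite random set $J\subset\Z^d$, the values $(\om_x)_{x\in J}$ and an indicator
variable $f$ are $\cA$-measurable, and that given $\cA$ the sites outside $J$ are fresh.
Suppose that $P(z\in J)\le\delta$ for all $z$. Then $\Phi=E[f\mid\om]$ satisfies, for
every integer $m\ge1$,
$$\bE\Phi^2\le(\bE\Phi)^2+m^2\delta\,\bE\Phi+\frac1m\sum_z\bE(\Phi-\Phi^z)_+^2.$$
\end{lemma}

\begin{proof}
Let $\Phi=\sum_I\Phi_I$ be the Hoeffding decomposition, indexed by finite sets $I$. Let
$g$ be the sum of the $\Phi_I$ over a finite family of sets of size $k\ge1$. Given
$\cA$, the terms with $I\cap J=\emptyset$ are orthogonal to each other and to the
constants. They are also orthogonal to the remaining terms, which depend on fewer than
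$k$ fresh sites. Therefore
$$E[g^2\mid\cA]\ge E[g\mid\cA]^2+\sum_{I\cap J=\emptyset}\|\Phi_I\|_2^2.$$
Taking expectations gives
$\|E[g\mid\cA]\|_2^2\le\sum_IP(I\cap J\ne\emptyset)\|\Phi_I\|_2^2\le k\delta\|g\|_2^2$.
Since $\|g\|_2^2=E\big[fE[g\mid\cA]\big]$, it follows that
$\|g\|_2^2\le k\delta Ef^2=k\delta\,\bE\Phi$. We use this for $k\le m$. For $k>m$ we
use the identity $\sum_I|I|\,\|\Phi_I\|_2^2=\sum_z\bE(\Phi-\Phi^z)_+^2$.
\end{proof}

\section{The flux through a site}\label{s:flux}

The estimate in this section does not use (SP).

\begin{proposition}\label{P:flux}
We have $N(0)\prec T$.
\end{proposition}

\begin{proof}
Fix a finite set $Q\ni0$, and write
$$h=h_0,\qquad N=\sum_{x\in Q}h(x)\ge1,\qquad\sG(z)=\sum_{x\in Q}G_{\{0\}}(x,z).$$
By monotone convergence it is enough to prove that $N\prec T$, uniformly in $Q$. We
first show that
\begin{equation}\label{e:loggrad}
N^{-2}\sum_z(\Delta_zN)^2\prec1.
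\end{equation}

The walk from $x\ne0$, conditioned on $\{\sigma_0<\tau\}$, is up to time $\sigma_0$ a
Markov chain with transition probabilities $\hat\om_z(e)=\beta\om_z(e)h(z+e)/h(z)$. Its
Green function is $G_{\{0\}}(x,z)h(z)/h(x)$, and its likelihood ratio with respect to
$P^x_\om$ is $\beta^{\sigma_0}/h(x)\le1/h(x)$. Let $H_z$ be the relative entropy of
$\hat\om_z$ with respect to $\om_z$. The chain rule for relative entropy gives
$$\sum_zG_{\{0\}}(x,z)h(z)H_z\le h(x)\log(1/h(x)).$$
By Pinsker's inequality,
$$\Gam(z)=h(z)^2\sum_e\frac{(\hat\om_z(e)-\om_z(e))^2}{\om_z(e)}\le2\kappa^{-1}h(z)^2H_z.$$
If $h(x)<T^{-4d}$, then $h(x)\log(1/h(x))\le2h(x)^{1/2}\le2T^{-d}\beta^{|x|/4}$. So
summing over $x\in Q$ gives $\sum_z\sG(z)\Gam(z)/h(z)\le CN\log T$. By
Lemma~\ref{L:pert},
\begin{equation}\label{e:grad2}
\sum_z(\Delta_zN)^2\le C\sum_z\sG(z)^2\Gam(z)\le CN\log T\cdot\sup_z\sG(z)h(z).
\end{equation}
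A walk which reaches $z$ before $\sigma_0\wedge\tau$ goes on to hit $0$ before $\tau$
with probability $h(z)$. Hence $\sG(z)h(z)\le G(z,z)N$. For $|z|>T^2$ and large $T$ we
also have $\sG(z)h(z)\le CT^{d+1}\beta^{|z|}\le1$. Now \eqref{e:loggrad} follows from
\eqref{e:loc}. Note also that its left side is always at most $CT\log T$.

Fix $\eps>0$ and let $\rho=T^{-1-3\eps}$. A \emph{cloud} consists of a Poisson$(\rho)$
number of walks from each site of $Q$, which are independent given $\om$ and have
independent lifetimes distributed as $\tau$. Given $\om$, a cloud visits $0$ with
probability $1-e^{-\rho N}$. Take $p$ clouds, independent given $\om$. Let $f$ be the
indicator that each of them visits $0$, let $J$ be the set of all visited sites, and let
$\cA$ be generated by the paths and the environment on $J$. By \eqref{e:meanN},
Lemma~\ref{L:SS} applies with
$$\delta=p\rho T,\qquad\Phi=(1-e^{-\rho N})^p.$$

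Since $y\mapsto1-e^{-\rho y}$ is increasing and concave and vanishes at $0$, we have
$(\Phi-\Phi^z)_+\le p\,\Phi\,\Delta_zN/N$. So by \eqref{e:loggrad}, for any $A$ and all
large $T$,
$$\sum_z\bE(\Phi-\Phi^z)^2_+\le T^\eps\,\bE\Phi^2+T^{-A}.$$
Put $m_p=\bE(1-e^{-\rho N})^p$, so that $m_p\le m_1\le T^{-3\eps}$. Lemma~\ref{L:SS}
with $m=\lceil2T^\eps\rceil$ yields
$$m_{2p}\le2m_p^2+2m^2p\,T^{-3\eps}m_p+T^{-A}\le C_pT^{-\eps}m_p+T^{-A}.$$
By induction, $m_{2^j}\le C_jT^{-j\eps}$ for every $j$. Finally,
$\bP(N\ge T^{1+3\eps})\le(1-e^{-1})^{-2^j}m_{2^j}$.
\end{proof}

\section{Decay of hitting probabilities}\label{s:decay}

From now on we assume (SP) as well. In this section $T$ is an integer, and we use the
bound $P(\tau>T)\ge1/4$. The Pl\"unnecke--Ruzsa inequality for different summands
\cite{R} implies that, for finite non-empty subsets of an abelian group,
\begin{equation}\label{e:PR}
|B_1+\dots+B_k|\le|S|^{1-k}\prod_{i=1}^k|S+B_i|.
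\end{equation}

\begin{lemma}\label{L:mean}
For large $T$ and every finite set $S$,
$$\bE N(S)\ge c\,|S|^{1-1/d'}\,T^{1/d'+\alpha}.$$
\end{lemma}

\begin{proof}
Let $R_i$ be the range of $X^i$ up to time $T$, let $x_i=\pi X^i_T$, and let
$\mathcal V=|\det(x_1,\dots,x_{d'})|$. We claim that
\begin{equation}\label{e:vol}
|R_1+\dots+R_{d'}|\ge c\,\mathcal V.
\end{equation}
We may assume that $\mathcal V>0$. Let $f_i:[0,1]\to\R^{d'}$ parametrize the polygonal
path of $\pi X^i$, and extend it to $\R$ by $f_i(t+1)=f_i(t)+x_i$. The map
$f(t_1,\dots,t_{d'})=\sum_if_i(t_i)$ is continuous and differs from an invertible linear
map by a bounded function. By Brouwer's theorem it is onto. So the translates of
$f([0,1]^{d'})$ by the lattice generated by the $x_i$ cover $\R^{d'}$, and this set has
Lebesgue measure at least $\mathcal V$. It lies within distance $d'$ of
$\pi(R_1+\dots+R_{d'})$, which proves \eqref{e:vol}.

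By \eqref{e:PR} with $B_i=-R_i$, we get
$\prod_i|S-R_i|\ge c|S|^{d'-1}\mathcal V$. Independence and Jensen's inequality give
$$\aE|S-R_1|\ge\aE\prod_i|S-R_i|^{1/d'}\ge c\,|S|^{1-1/d'}\,\aE\,\mathcal V^{1/d'}.$$
The lemma now follows from \eqref{e:meanN} and (SP).
\end{proof}

\begin{lemma}\label{L:lower}
Uniformly over non-random sets $S\subset B(T)$ with $|S|\ge T^{1-\alpha/8}$, we have
$N(S)\ge T^{1+3\alpha/4}$ w.o.p.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:mean}, $\bE N(S)\ge cT^{1+7\alpha/8}$. Let $\sG(z)=\sum_xG_S(x,z)$. Then
$\sG(z)\le N(z)G(z,z)\prec T$ by Proposition~\ref{P:flux}. Lemma~\ref{L:pert}, applied
to $h_S$, gives
$$\sum_z(\Delta_zN(S))^2\le C\sum_z\sG(z)^2\Gam(z),\qquad\sum_z\sG(z)\Gam(z)\le N(S).$$
For $|z|>T^2$ we have $\Gam(z)\le\beta^{|z|}$ and $\sG(z)\le CT^{d+1}$, so these sites
contribute at most $1$ to the first sum. Let $y=\|N(S)-\bE N(S)\|_p$. By \eqref{e:ES}
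and H\"older's inequality,
$$y^2\le T^{1+o(1)}\big(\bE N(S)+y\big).$$
Thus $y\le T^{-\alpha/4}\,\bE N(S)$ for large $T$. As $p$ is arbitrary,
$N(S)\ge\frac12\bE N(S)$ w.o.p.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(a)]
Let $\lam=T^{-\alpha/2}$. On the event $\{T/2<\sigma_z\le T\}$, put
$S=\{X_0,\dots,X_{\sigma_z}\}$. We consider two cases.

Suppose first that $h_z<\lam$ somewhere on $S$. From such a point, the probability of
hitting $z$ within $T$ steps is at most $4\lam$. By the strong Markov property this case
has $P^0_\om$-probability at most $4\lam$, for every $\om$.

Suppose next that $h_z\ge\lam$ on $S$. Then $N(z)\ge\lam N(S)$, again by the strong
Markov property. By \eqref{e:loc}, we have $|S|\ge T^{1-\alpha/8}$ w.o.p. Given the path
up to time $\sigma_z$, the sites outside $S$ are fresh, and $N(S)$ depends only on them.
So Lemma~\ref{L:lower} applies, and w.o.p.\ $N(z)\ge T^{1+\alpha/4}$ in this case. By
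Proposition~\ref{P:flux}, the second case therefore has $\aP$-probability at most
$C_AT^{-A}$ for every $A$.

It follows that $P^0_\om(T/2<\sigma_z\le T)\le5T^{-\alpha/2}$ w.o.p. Since
$\sigma_z\ge|z|$, summing over the powers of two $T\ge|z|$ proves the bound, with any
$\gamma<\alpha/2$. By the Borel--Cantelli lemma, almost surely some site is visited with
quenched probability less than one. The chain is irreducible, so it is transient.
\end{proof}

\section{Finding local patterns}\label{s:hit}

Decrease $\gamma$ if necessary so that $1/\gamma$ is an integer. For a large integer $r$
put
$$K=r^{d+2},\qquad\varrho=r^{(2d+7)/\gamma},\qquad t=(K\varrho)^{2d},\qquad s=t^{2d+1}.$$
Thus $s=r^D$ for a constant $D$. In this section the large parameter is $r$. Call a set
$\Lambda\subset\Z^d$ \emph{thick} if, for some $e\in\cU$, it meets every edge
$\{y,y+e\}$.

\begin{proposition}\label{P:hit}
Let $\Lambda$ be thick. Let $E$ be an event determined by the environment in $B(r)$,
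such that $\aP(\theta_{X_t}\om\in E)\ge1/r$. Call $y$ a \emph{target} if $y\in\Lambda$
and $\theta_y\om\in E$. Then, w.o.p.\ and uniformly in $E$ and $\Lambda$,
$$P^0_\om(X\text{ visits a target by time }2s)\ge1-1/r.$$
\end{proposition}

\begin{proof}
\emph{Step 1: trials.} Let $S$ be finite and $z\notin S$. A walk from $z$
\emph{succeeds off $S$} if, for some $j\le t$, the site $X_j$ is a target and $S$ is
disjoint from $\{X_0,\dots,X_j\}\cup B(X_j,r)$. The quenched probability of this event
depends only on the environment in $B(z,t+r)\setminus S$. Let $q(S,z)$ be its
$\aP^z$-probability.

Let $z_1,z_2,\dots$ be the points of $\cR=\{X_0,\dots,X_s\}$ in order of first visit.
Put $S_i=\{z_1,\dots,z_{i-1}\}$ and $q_i=q(S_i,z_i)$. Trial $i$ is successful if the walk,
from its first visit to $z_i$, succeeds off $S_i$.

Divide the trials into classes according to the residue of $z_i$ modulo $m=2(t+r)+1$.
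Within a class the boxes $B(z_i,t+r)$ are disjoint, and each trial ends before the next
begins. At the start of trial $i$, condition on the path so far and on the environment
in the boxes of the earlier trials of its class. This determines the outcomes of those
trials, and leaves $B(z_i,t+r)\setminus S_i$ fresh. So trial $i$ is successful with
conditional probability $q_i$. The product of the factors
$e^{q_i}1_{\{\text{trial }i\text{ fails}\}}$ along a class is therefore a supermartingale.
Hence
\begin{equation}\label{e:trials}
\aP\Big(\text{no target is visited by time }2s,\ \sum_iq_i\ge m^dr\Big)\le m^de^{-r}.
\end{equation}

\emph{Step 2: first contacts.} We bound $\sum_iq_i$ from below, for a fixed sequence
$(z_i)$. For a path $w=(w_0,\dots,w_t)$ from $0$ which leaves $B(K\varrho)$, set
$$\mu(w)=\aP\big((X_0,\dots,X_t)=w,\ \theta_{w_t}\om\in E\big).$$
A path of length $t$ which stays in $B(K\varrho)$ visits some site at least $c\sqrt t$
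times. So by \eqref{e:loc}, the total mass $\|\mu\|$ is at least $1/(2r)$ for large $r$.

Call $x\in\Z^d$ \emph{useful} for $w$ if the path $x+w$ meets $\cR$, the point $x+w_t$
lies in $\Lambda$, and $B(x+w_t,r)$ does not meet $\cR$. In this case let $i(x,w)$ be the
least $i$ such that $z_i$ lies on $x+w$. Suppose that a walk from $x$ follows $x+w$ and
that $\theta_{x+w_t}\om\in E$. Then it hits $z_i$, where $i=i(x,w)$, and from that time it
succeeds off $S_i$. By stationarity and the quenched Markov property, for every $x$ and
$i$,
$$\sum_w\mu(w)\,1_{\{x\text{ useful for }w,\ i(x,w)=i\}}\le q_i\,1_{\{|x-z_i|\le t\}}.$$
Let $n(w)$ be the number of useful $x$. Summing over $x$ and $i$ gives
\begin{equation}\label{e:contact}
\sum_iq_i\ge(2t+1)^{-d}\sum_w\mu(w)\,n(w).
\end{equation}

\emph{Step 3: counting.} Since $w$ leaves $B(K\varrho)$, we can choose a set
$A_w\subset\{w_t-w_j:j\le t\}$ of $K$ points at mutual distances at least $\varrho$. The
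point $x$ is useful if $x+w_t$ lies in $\Lambda\cap(\cR+A_w)$ but not in $\cR+B(r)$. Let
$e$ be as in the definition of a thick set, and let $n_e$ be the number of $y$ such that
$y,y+e\in\cR$. Every translate of $\cR$ contains at least $n_e/2$ points of $\Lambda$.
By inclusion--exclusion,
\begin{equation}\label{e:count}
n(w)\ge\tfrac12Kn_e-\Theta(w)-(2r+1)^d(s+1),
\end{equation}
where
$$\Theta(w)=\sum_{a,b\in A_w,\ a\ne b}\big|\cR\cap(\cR+a-b)\big|.$$

Now let $\cR$ be random again. W.o.p.\ at least $\kappa s/2$ of the first $s$ steps equal
$e$, and so $n_e\ge s/r$ w.o.p.\ by \eqref{e:loc}. By Theorem~\ref{T:main}(a), w.o.p.\ we
have $P^x_\om(X\text{ visits }y)\le\varrho^{-\gamma}$ for all $x\in B(s)$ and
$|y-x|\ge\varrho$. Apply the Markov property at the earlier of the two visits counted in
$|\cR\cap(\cR+a-b)|$. In such an environment we get, for every $w$,
$$E^0_\om\Theta(w)\le2(s+1)K^2\varrho^{-\gamma}\le s/r^2.$$
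So, with $P^0_\om$-probability at least $1-2r^{-2}$, we have $n_e\ge s/r$ and the average
of $\Theta$ under $\mu/\|\mu\|$ is at most $s$. On this event the average of $n(w)$ is at
least $s$, by \eqref{e:count}. Then \eqref{e:contact} gives
$$\sum_iq_i\ge\frac{s}{2r(2t+1)^d}\ge m^dr.$$
Finally, w.o.p.\ the event in \eqref{e:trials} has $P^0_\om$-probability at most $r^{-2}$.
This proves the proposition.
\end{proof}

\section{Quenched and annealed moments}\label{s:mom}

Fix $\ell\in\R^d$ with $|\ell|=1$ and a number $v\in[-1,1]$, and put
$$Y_k=\ell\cdot(X_k-X_0)-vk,\qquad M_T=\aE Y_\tau,\qquad V_T=\aE Y_\tau^2.$$
For $a\in[0,1]$ consider the statement
\begin{equation}\tag{$H_a$}
\max_{k\le T}|Y_k|\prec T^a\quad\text{under }\aP.
\end{equation}
It is trivially true for $a=1$. It implies that
$E^0_\om\max_{k\le\tau}|Y_k|^p\prec T^{ap}$ for every $p$.

For $\eta\in\R$ let $\phi_\eta(y)=(e^{i\eta y}-1)/(i\eta)$, with $\phi_0(y)=y$, and let
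$$u_\eta(x)=E^x_\om\phi_\eta(Y_\tau).$$
This is a stationary field. It has the form \eqref{e:F} with $S=\emptyset$,
$a(x,e)=\phi_\eta(\ell\cdot e-v)$ and $\zeta(e)=e^{i\eta(\ell\cdot e-v)}$. Since
$|u_\eta|\le\min(2T,2/|\eta|)$ and $|\beta\zeta(e)-1|\le1/T+2|\eta|$, its equation gives
\begin{equation}\label{e:harm}
\Big|u_\eta(x)-\sum_e\om_x(e)u_\eta(x+e)\Big|\le8.
\end{equation}

\begin{lemma}\label{L:local}
Assume $(H_a)$, and let $r=\lfloor T^b\rfloor$ for some fixed $b>0$. Then, uniformly in
$\eta$,
$$u_\eta(0)-\bE\big[u_\eta(0)\mid\om_x,\,x\in B(r)\big]\prec r^{-\gamma/2}T^a.$$
\end{lemma}

\begin{proof}
Theorem~\ref{T:main}(a) and \eqref{e:loc} give $\sup_{|z|>r}G(0,z)\prec r^{-\gamma}$. By
Lemma~\ref{L:pert} and the bound $|\phi_\eta(y)|\le|y|$,
$$\sum_{|z|>r}(\Delta_zu_\eta(0))^2\le C\sup_{|z|>r}G(0,z)\cdot E^0_\om Y_\tau^2
\prec r^{-\gamma}T^{2a}.$$
Now apply \eqref{e:ES}.
\end{proof}

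\begin{proposition}\label{P:mom}
Assume $(H_a)$ for some $a\in(0,1]$, and let $\delta=\delta(a)=a\gamma/(4D+4)$. Then
$$E^0_\om Y_\tau-M_T\prec T^{a-\delta},\qquad E^0_\om Y_\tau^2-V_T\prec T^{2a-\delta}.$$
\end{proposition}

\begin{proof}
Take $r=\lfloor T^{a/(D+1)}\rfloor$, with $t$ and $s$ as in Section~\ref{s:hit}. Let $u$ be
any one of the four fields $\pm T^{-a}\operatorname{Re}u_\eta$,
$\pm T^{-a}\operatorname{Im}u_\eta$, and let $\bar u=\bE u(0)$. Let $g(x)$ be the
conditional expectation of $u(x)$ given the environment in $B(x,r)$. Then $u\prec1$ and
$g\prec1$, and $u-g\prec r^{-\gamma/2}$ by Lemma~\ref{L:local}. By \eqref{e:harm}, for
every stopping time $\sigma\le2s$,
\begin{equation}\label{e:ost}
|E^0_\om u(X_\sigma)-u(0)|\le16sT^{-a}\le16/r.
\end{equation}

Fix a small $\eps>0$ and put $\lam=r^{-\gamma/2+\eps}$. Taking $\sigma=t$ in
\eqref{e:ost} shows that $\aE g(X_t)=\bar u+o(\lam)$. Since $g(X_t)-\bar u\le r^\eps$
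w.o.p., it follows that
$$\aP\big(g(X_t)\ge\bar u-\lam\big)\ge c\lam r^{-\eps}\ge1/r.$$
So Proposition~\ref{P:hit} applies with $E=\{g(0)\ge\bar u-\lam\}$ and $\Lambda=\Z^d$. Let
$\sigma$ be the minimum of $2s$ and the first time a target is visited. W.o.p.\ we have
$u\ge\bar u-2\lam$ at all targets in $B(2s)$, and $|u|\le r^\eps$ on all of $B(2s)$. Hence
\eqref{e:ost} gives $u(0)\ge\bar u-3\lam$ w.o.p. Using all four choices of $u$, we obtain
$$u_\eta(0)-\bE u_\eta(0)\prec r^{-\gamma/2}T^a\le CT^{a-2\delta}.$$

The case $\eta=0$ gives the first assertion. For the second take $\eta=T^{-a-\delta}$, and
use $|2\eta^{-1}\operatorname{Im}\phi_\eta(y)-y^2|\le\eta^2y^4$.
\end{proof}

\section{Quenched invariance principle}\label{s:clt}

Cut the time axis into consecutive \emph{blocks}, whose lengths are independent copies of
$\tau_T$. Let $Z_j$ be the increment of $Y$ over the $j$th block, and let $\mathcal F_j$
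be generated by $\om$ and the first $j$ blocks of the path. Under $(H_a)$,
Proposition~\ref{P:mom} and the Markov property give, uniformly in $j\le T^2$,
\begin{equation}\label{e:blocks}
\aE[Z_j\mid\mathcal F_{j-1}]-M_T\prec T^{a-\delta},\qquad
\aE[Z_j^2\mid\mathcal F_{j-1}]-V_T\prec T^{2a-\delta}.
\end{equation}
In addition, the oscillation of $Y$ on each of these blocks is $\prec T^a$.

\begin{lemma}\label{L:scale}
The limit $\mathbf v=\lim_T\aE X_\tau/T$ exists. With $v=\ell\cdot\mathbf v$, the statement
$(H_{1/2})$ holds, $|M_T|\le T^{1/2-\delta(1/2)+o(1)}$, and $V_T/T$ converges to a limit
$V(\ell)$. If $V(\ell)=0$ then $(H_0)$ holds.
\end{lemma}

\begin{proof}
Assume $(H_a)$ with $a>0$, and let $T\le T'\le2T$. The time $\tau_{T'}$ is distributed as
the total length of a geometric number of blocks, with mean $T'/T$. So \eqref{e:blocks}
gives
\begin{equation}\label{e:Mrec}
|M_{T'}/T'-M_T/T|\le T^{a-1-\delta+o(1)}.
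\end{equation}
Taking $a=1$ and $v=0$ shows that $\mathbf v$ exists. From now on $v=\ell\cdot\mathbf v$,
so that $M_T/T\to0$. Summing \eqref{e:Mrec} over dyadic scales gives
$|M_T|\le T^{a-\delta+o(1)}$. Thus the conditional means of the $Z_j$ are
$\prec T^{a-\delta}$. Expanding the square of a sum of blocks, we then get
\begin{equation}\label{e:Vrec}
|V_{T'}/T'-V_T/T|\le T^{2a-1-\delta+o(1)}.
\end{equation}

W.o.p.\ the first $\lceil2T^\delta\rceil$ blocks cover the time interval
$[0,T^{1+\delta}]$. The sum of their conditional means is $\prec T^a$. The remaining
martingale has increments $\prec T^a$, and predictable quadratic variation
$\prec T^\delta V_T+T^{2a}$. By the Burkholder--Rosenthal inequality
\cite[Theorem 21.1]{Bu},
\begin{equation}\label{e:improve}
\max_{k\le T^{1+\delta}}|Y_k|\prec(T^\delta V_T)^{1/2}+T^a.
\end{equation}

Since $V_T\le T^{2a+o(1)}$, this shows that $(H_a)$ implies $(H_{a'})$, where
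$a'-\frac12=(a-\frac12)/(1+\delta(a))$. Iterating from $a=1$, we obtain $(H_a)$ for every
$a>1/2$, which is the same as $(H_{1/2})$. Then \eqref{e:Vrec} shows that $V_T/T$
converges.

Suppose that the limit is $0$, and that $(H_a)$ holds with $0<a\le1/2$. Summing
\eqref{e:Vrec} over dyadic scales gives $V_T\le T^{2a-\delta+o(1)}$. So \eqref{e:improve}
yields $(H_{a'})$ with $a'=a/(1+\delta(a))$. The iterates of this map tend to $0$, and so
$(H_0)$ holds.
\end{proof}

\begin{lemma}\label{L:nondeg}
We have $V(\ell)>0$ for every $\ell$ with $|\ell|=1$.
\end{lemma}

\begin{proof}
Suppose not, so that $(H_0)$ holds. Let $\chi=u_0$. Then $\chi\prec1$, and the equation
for $\chi$ shows that
$$\mathcal M_k=Y_k+\chi(X_k)-T^{-1}\sum_{j=1}^k\chi(X_j)$$
is a $P^0_\om$-martingale. For $k\le T^{1/2}$ the last term is $\prec T^{-1/2}$, and
\begin{equation}\label{e:small}
\aE(\mathcal M_k-\mathcal M_0)^2\le T^{o(1)}.
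\end{equation}
Take $r=\lfloor T^{1/(4D)}\rfloor$, so that $s\le T^{1/4}$. We claim that there is $c>0$
such that, w.o.p., from every starting point in $B(T)$, the martingale moves by at least
$c$ within $2s$ steps with quenched probability at least $c$. By Doob's inequality, each
of about $T^{1/2}/(2s)$ consecutive time intervals then contributes at least a constant to
\eqref{e:small} with $k=\lfloor T^{1/2}\rfloor$. This is a contradiction. By stationarity
it is enough to prove the claim for the starting point $0$.

If $v\ne0$, note that $X_2=X_0$ with probability at least $\kappa^2$. On this event
$\mathcal M_2-\mathcal M_0=-2v+o(1)$, which proves the claim.

Let $v=0$, and let $g(x)$ be the conditional expectation of $\chi(x)$ given the
environment in $B(x,r)$. By Lemma~\ref{L:local}, w.o.p.\ $|\chi-g|\le1/20$ on $B(T)$.
Since $g(X_t)\prec1$, there is an interval $I=[b,b+1/20]$ such that
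$\aP(g(X_t)\in I)\ge1/r$. For real $y$ the set
$$\Lambda_y=\{x\in\Z^d:|\ell\cdot x+b-y|\ge1/2\}$$
is thick, because $\ell\cdot e=1$ for some $e\in\cU$. Apply Proposition~\ref{P:hit} with
$E=\{g(0)\in I\}$, simultaneously for all the sets $\Lambda_y$ with $y\in\frac1{20}\Z$ and
$|y|\le3T$. One of these $y$ is within $1/20$ of $\chi(0)$. Every corresponding target
$x\in B(T)$ satisfies $|\ell\cdot x+\chi(x)-\chi(0)|\ge7/20$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(b)]
By Lemma~\ref{L:scale} and polarization, $T^{-1}$ times the annealed second moment matrix
of $X_\tau-\mathbf v\tau$ converges. By Lemma~\ref{L:nondeg} the limit is
$\Sigma\Sigma^{\mathsf T}$ for an invertible matrix $\Sigma$.

Let $\delta=\delta(1/2)$. Given $n$, put $T=n^{1/(1+\delta)}$, so that $n/T=T^\delta$, and
write $\bar X_k=X_k-X_0-k\mathbf v$. Apply Proposition~\ref{P:mom} and
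Lemma~\ref{L:scale} with $\ell=e_i$ and $\ell=e_i+e_j$, $i\ne j$, where the $e_i$ are the
coordinate vectors. By the Borel--Cantelli lemma, for $\bP$-a.e.\ $\om$ the following hold
for all large $n$, uniformly in $x\in B(n^2)$:
$$|E^x_\om\bar X_\tau|\le T^{1/2-3\delta/4},\qquad
E^x_\om\bar X_\tau\bar X_\tau^{\mathsf T}=T\big(\Sigma\Sigma^{\mathsf T}+o(1)\big),\qquad
E^x_\om\max_{k\le\tau}|\bar X_k|^3\le T^{3/2+\delta/4}.$$

Fix such an $\om$, and consider $O(T^\delta)$ blocks. With probability tending to one they
all start in $B(n^2)$. The sum of the conditional means of the increments of $\bar X$ is
$O(T^{1/2+\delta/4})=o(\sqrt n)$. The third bound gives Lyapunov's condition, and shows
that the largest oscillation within a block is $o(\sqrt n)$ in probability. By the
martingale functional CLT \cite[Theorem 7.1.4]{EK}, the process $n^{-1/2}\bar X$, observed
at the end of block number $\lfloor tT^\delta\rfloor$, converges in law to $\Sigma W$. That
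block ends at time $nt+o(n)$ in probability, locally uniformly in $t$. This proves
\eqref{e:fclt} under $P^0_\om$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
Let $(X_n-b_n)/a_n$ converge in law to a vector $Z$ which is not confined to an affine
hyperplane, and put $Z^i_n=(X^i_n-b_n)/a_n$. Then $a_n^{-d}\det(X^1_n,\dots,X^d_n)$ equals
the determinant of the $d+1$ vectors
$$(1,-b_n/a_n),\ (1,Z^1_n),\ \dots,\ (1,Z^d_n)$$
in $\R^{d+1}$. The vector $(1,Z)$ is not confined to a linear hyperplane. So any fixed unit
vector and $d$ independent copies of $(1,Z)$ are linearly independent with positive
probability. By compactness of the sphere, for large $n$,
\begin{equation}\label{e:det}
\aE|\det(X^1_n,\dots,X^d_n)|^{1/d}\ge c\,a_n\max(1,|b_n|/a_n)^{1/d}.
\end{equation}
Hence (SP) holds if $a_n\ge n^\nu$ with $\nu>1/d$. Part (b) now follows from
Theorem~\ref{T:main} and convergence of types. Since $1/2>1/d$, the annealed CLT implies
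(SP), which gives (a).
\end{proof}

\begin{remark}\label{R:plane}
Let $d=2$ and assume (NT). Then (SP) holds if and only if the AFCLT holds with
$\mathbf v\ne0$, and in that case so does the QFCLT. Indeed, if the AFCLT holds with
$\mathbf v\ne0$, then the right side of \eqref{e:det} is of order $n^{3/4}$, which gives
(SP). Conversely, suppose that (SP) holds and that $\mathbf v=0$. By
Theorem~\ref{T:main}(b) and \eqref{e:loc}, with probability at least $1/2$ the walk visits
$n^{1-o(1)}$ distinct sites of $B(C\sqrt n)$. By Theorem~\ref{T:main}(a), the expected
number of such sites is $O(n^{1-\gamma/2})$, a contradiction. So a planar walk with zero
speed and no traps cannot spread polynomially faster than $\sqrt n$ in the sense of (SP).
\end{remark}

\end{document}
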